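\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\TT}{{\mathbb T^3}}
\newcommand{\R}{\mathbb R}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
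\newcommand{\bF}{\mathbb F}
\newcommand{\bM}{\mathbb M}
\newcommand{\bD}{\mathbb D}
\newcommand{\Ex}{\mathbb E}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}}
\numberwithin{equation}{section}
\allowdisplaybreaks[2]

\title[Compressible Navier--Stokes system with degenerate viscosity]
{Global finite-energy weak solutions to the three-dimensional compressible
Navier--Stokes system with degenerate viscosity for $1<\gamma\leq5/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the kinetic theory of gases the viscosity depends on the temperature.
For isentropic flow it therefore depends on the density and vanishes at
vacuum. These laws lie outside the Lions--Feireisl theory and, in general,
violate the Bresch--Desjardins relation. We prove that the isentropic
Navier--Stokes system on the three-dimensional torus, with Stokes' relation
and any concave shear viscosity vanishing at least like a power of the
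density, has a global weak solution satisfying the energy equality, for
every $1<\gamma\leq5/3$ and all finite-energy data. The power laws of
Chapman--Enskog theory and Sutherland's law are included. We also prove that
weak--strong uniqueness fails in this class: every nonconstant smooth datum
with positive density has infinitely many such solutions on every initial
time interval. The proof is a convex integration scheme. Its main new step
concentrates shear in thin corrugated layers of nearly zero density, which
transmit any stress at arbitrarily small cost in energy and dissipation.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the following system on $\TT=\R^3/\mathbb Z^3$:
\begin{equation}\label{eq:cns}
\left\{
\begin{aligned}
&\partial_t\rho+\Div(\rho u)=0,\\
&\partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla\rho^\gamma
 =\Div\bigl(2\mu(\rho)D(u)\bigr).
\end{aligned}
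\right.
\end{equation}
The unknowns are the density $\rho\geq0$ and the velocity $u$, and
\[
D(u)=\sym\nabla u-\tfrac13(\Div u)\Id
\]
is the trace-free rate of strain. Thus the second viscosity coefficient is
given by Stokes' relation $\lambda=-\frac23\mu$. Our assumptions are
\begin{equation}\label{eq:parameters}
\begin{gathered}
1<\gamma\leq\tfrac53,\qquad
\mu\text{ is smooth, positive and concave on }(0,\infty),\\
0\leq\mu(\rho)\leq C\rho^\alpha\quad\text{for }0\leq\rho\leq1
\text{ and some }\alpha>0.
\end{gathered}
\end{equation}
Put $m=\rho u$ and $Q_T=(0,T)\times\TT$.

These assumptions come from the physics of dilute gases, whose adiabatic
exponents lie in $(1,5/3]$. The Chapman--Enskog expansion gives a shear
viscosity proportional to $\theta^\omega$, where $\theta$ is the temperature
and $1/2\leq\omega\leq1$ \cite{CC}. In isentropic flow $\theta$ is
proportional to $\rho^{\gamma-1}$, so $\mu=c\rho^{\omega(\gamma-1)}$; see
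\cite{LXY}. This function satisfies \eqref{eq:parameters}. So does
Sutherland's law $\mu=c(\theta^{-1/2}+\theta_0\theta^{-3/2})^{-1}$, since a
harmonic mean of positive concave functions is concave. Stokes' relation is
exact for monatomic gases and is the customary hypothesis for air.

There are two existence theories for large data. The first assumes constant
viscosity. Lions \cite{Lions} treated $\gamma\geq9/5$, and Feireisl,
Novotn\'y and Petzeltov\'a \cite{FNP} treated $\gamma>3/2$. Recently Hong,
Peng and Zhu \cite{HPZ} reached $\gamma>4/3$ on the torus. Their test
function comes from optimal transport and, as in Serre's compensated
integrability \cite{Serre}, it exploits the positivity of the momentum flux.
Liu and Zhang \cite{LZ} then reached $\gamma>9/8$ on $\R^3$. All these proofs
use the bound $u\in L^2_tH^1_x$, which is lost when $\mu(0)=0$.

The second theory allows $\mu(0)=0$, but it needs the Bresch--Desjardins
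relation $\lambda=2(\rho\mu'-\mu)$. That relation gives an additional
entropy, which controls the density gradient \cite{BD}. Stability was proved
by Mellet and Vasseur \cite{MV}, and existence by Vasseur and Yu \cite{VY},
Li and Xin \cite{LX}, and Bresch, Vasseur and Yu \cite{BVY}. The relation is
compatible with Stokes' relation only for $\mu=c\rho^{2/3}$, an endpoint
excluded in \cite{BVY}. Without it, the energy controls no derivative of the
density, and it controls the strain only away from vacuum. As far as we
know, global weak solutions of \eqref{eq:cns}--\eqref{eq:parameters} have not
been constructed for general large data, even smooth ones, for any $\gamma$
or $\mu$.

We construct them by convex integration, in the framework of subsolutions
introduced by De Lellis and Sz\'ekelyhidi \cite{DS}. For the isentropic Euler
system, this method gives global admissible solutions for dense sets of data
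\cite{CVY,BM}. A theorem for all data has just appeared for the
incompressible Euler equations \cite{Inc}. For viscous fluids, the
constructions of Buckmaster and Vicol \cite{BV} and, for hypo-viscous
compressible flow, of Li, Qu, Zeng and Zhang \cite{LQZZ} do not provide the
energy inequality. The solutions below have finite dissipation, satisfy the
energy equality, and take arbitrary prescribed data.

\subsection{Main results}

The data are assumed to satisfy
\begin{equation}\label{eq:data}
\rho_0\geq0,\qquad \mathfrak m:=\int_\TT\rho_0\,dx>0,\qquad
E_0:=\int_\TT\Bigl(\frac{|m_0|^2}{2\rho_0}
+\frac{\rho_0^\gamma}{\gamma-1}\Bigr)dx<\infty.
\end{equation}
In such quotients, $0/0=0$ and $a/0=+\infty$ for $a>0$.

Because the viscosity degenerates, the strain has to be defined in a weighted
space. As in \cite{Zhikov}, we take the closure of smooth functions. Let
$\mathbb S_0$ be the space of trace-free symmetric matrices. For a bounded
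time interval $I$, let $\cW_\rho(I)$ be the closure of the pairs
$(\phi,D(\phi))$, $\phi\in C^\infty(\bar I\times\TT;\R^3)$, in
\begin{equation}\label{eq:hilbert}
L^2(I\times\TT,\rho\,dx\,dt;\R^3)\times
L^2(I\times\TT,\mu(\rho)\,dx\,dt;\mathbb S_0).
\end{equation}
This space is invariant under multiplication by smooth functions of time.
If $(u,\bD)\in\cW_\rho(I)$, then $\bD=D(u)$ in distributions on every open
set where $\rho$ has a positive lower bound.

\begin{definition}[Finite-energy weak solution]\label{def:weak}
A finite-energy weak solution of \eqref{eq:cns} is a triple $(\rho,u,\bD)$
with the following properties. For every $T>0$,
\[
0\leq\rho\in L^\infty(0,T;L^\gamma),\qquad
\sqrt\rho\,u\in L^\infty(0,T;L^2),\qquad (u,\bD)\in\cW_\rho(0,T).
\]
For all smooth scalar $\phi$ and vector $\Phi$ with compact support in
$[0,\infty)\times\TT$,
\begin{gather*}
\iint(\rho\,\partial_t\phi+m\cdot\nabla\phi)+\int_\TT\rho_0\phi(0)=0,\\
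\iint\Bigl(m\cdot\partial_t\Phi+
\bigl(\rho u\otimes u+\rho^\gamma\Id-2\mu(\rho)\bD\bigr):\nabla\Phi\Bigr)
+\int_\TT m_0\cdot\Phi(0)=0.
\end{gather*}
Finally, the quantities
\[
E(t)=\int_\TT\Bigl(\frac{|m|^2}{2\rho}+\frac{\rho^\gamma}{\gamma-1}\Bigr)dx,
\qquad \cD(t)=\int_\TT2\mu(\rho)|\bD|^2dx
\]
satisfy $-\int E\psi'+\int\cD\psi\leq E_0\psi(0)$ for all
$0\leq\psi\in C_c^\infty([0,\infty))$.
\end{definition}

We always take the representative of $(\rho,m)$ that is weakly continuous in
time.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:parameters} and \eqref{eq:data}. Then \eqref{eq:cns} has a
global finite-energy weak solution. More precisely, the data determine a time
$T_*\in[0,\infty]$ with the following properties.
\begin{enumerate}
\item[(i)] On $[0,T_*)$ all finite-energy weak solutions have the same
density and momentum, and $\cD=0$.
\item[(ii)] There is a finite-energy weak solution such that
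\begin{equation}\label{eq:equality}
E(t)+\int_0^t\cD(s)\,ds=E_0\qquad\text{for every }t\neq T_*.
\end{equation}
On $(T_*,\infty)$ it satisfies
\[
\rho\in C_tL^2_x,\qquad \sqrt\rho\,u\in C_tL^2_x,\qquad
u\in L^1_{\mathrm{loc}}\bigl((T_*,\infty);W^{1,1}\bigr).
\]
On that interval $\rho>0$ and $\bD=D(u)$ almost everywhere, and the
continuity equation holds in the renormalized sense.
\item[(iii)] For every $T>T_*$, infinitely many solutions as in \textup{(ii)}
differ from one another on $(T_*,T)$.
\item[(iv)] Every global weak solution $(\rho,m)$ of the isentropic Euler
system with the same data and with $E\leq E_0$ is a limit, in $L^1(Q_T)$ for
all $T$, of solutions as in \textup{(ii)}.
\end{enumerate}
\end{theorem}

The phase without dissipation is empty for regular data, except in the
trivial case.

\begin{theorem}\label{thm:smooth}
Assume \eqref{eq:parameters}. If $(\rho_0,m_0)\in H^3(\TT)$ is not constant
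and $\min\rho_0>0$, then $T_*=0$. Hence, on every interval $(0,T)$, these
data have infinitely many finite-energy weak solutions that satisfy the
energy equality at all times.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:smooth} shows that the energy inequality, and even the
energy equality, does not imply weak--strong uniqueness for \eqref{eq:cns}.
It applies to $\mu=\rho^{2/3}$, for which the Bresch--Desjardins relation
holds. Note also that the viscosity in Theorem~\ref{thm:main}(iv) is fixed.
\end{remark}

\begin{remark}
We do not claim that these solutions satisfy a local energy inequality, or
that a standard approximation scheme selects them. The proof needs both
$\mu(0)=0$ and the absence of bulk viscosity. It says nothing about constant
viscosity with $\gamma\leq9/8$.
\end{remark}

\subsection{Proof strategy}

\subsubsection{A convex relaxation}
We relax \eqref{eq:cns} in two ways. We add a Reynolds stress $R\succeq0$,
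which is charged the energy $\frac12\tr R$. We also replace the viscous
stress by an \emph{arbitrary} trace-free tensor $S$, which is charged the
dissipation $|S|^2/(2\mu(\rho))$. The relaxed problem is convex because
$\gamma\leq5/3$ and $\mu$ is concave. This use of $\gamma\leq5/3$ is due to
Chen, Vasseur and Yu \cite{CVY}.

The time $T_*$ is the first time at which some relaxed solution can leave
part of $E_0$ unused. Before $T_*$, a duality argument shows that the relaxed
solution is a weak solution without dissipation. After $T_*$, we restart
relaxed solutions at times tending to $T_*$ and average them. Restarting is
the concatenation used in \cite{BFH,FJL}. The average has unused energy at
every $t>T_*$, and it can be made smooth there.

\subsubsection{Restoring the constitutive law}
The main step removes the defect $D(u)-S/(2\mu(\rho))$. A fine sawtooth added
to the velocity changes the shear in the bulk and places the opposite shear
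in thin layers. This kinematic device is familiar from \cite{Alberti,DO}. We
empty the layers of gas, so that shearing them dissipates almost nothing. The
stress must then cross the layers through $R$, which cannot carry tension.
For flat layers this would require a correction of order one. For corrugated
layers, the tension is absorbed by a small nonnegative tensor that is almost
divergence-free.

\subsubsection{Removing the Reynolds stress}
We replace $R$ by the momentum flux of finitely many small, rapidly
oscillating parcels of gas. They resemble the traveling blocks of Modena and
Sattig \cite{MS}. Their velocity is small in $W^{1,1}$, so the constitutive
defect they create is small in $L^1$. Alternating the two steps gives a
strongly convergent sequence. Every error must be written as the divergence
of a \emph{nonnegative} tensor that is small in $L^1$. Lemma~\ref{lem:positive}
does this.

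\medskip
Section~\ref{sec:relaxed} states the intermediate results and proves
Lemma~\ref{lem:positive}. Section~\ref{sec:layers} constructs the layers.
Section~\ref{sec:parcels} constructs the parcels and proves both theorems.
Appendix~\ref{app:relax} treats the relaxed problem.

\section{Relaxed Solutions and Main Estimates}\label{sec:relaxed}

Write $\bF(\rho,m)=m\otimes m/\rho+\rho^\gamma\Id$. Norms $\|\cdot\|_p$ and
single integrals without a domain refer to $\TT$. For a smooth vector field
$f$ with zero mean, put $w=\Delta^{-1}f$ and
\[
\mathcal Rf=\nabla w+(\nabla w)^{\mathsf T}-(\Div w)\Id.
\]
Then $\mathcal Rf$ is symmetric, $\Div\mathcal Rf=f$, and
$\|\mathcal Rf\|_\infty\leq C\|f\|_\infty$.

\begin{definition}\label{def:relaxed}
A \emph{relaxed solution} is a tuple $\cU=(\rho,m,S,R)$ on
$(0,\infty)\times\TT$. Here $\rho\geq0$, $m$ and $S\in\mathbb S_0$ are
measurable functions, and $R(t)$ is a weak-star measurable family of
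nonnegative symmetric matrix-valued measures. We require
\begin{equation}\label{eq:budget}
\cE(t):=E(t)+\frac12\int\tr R(t)+\int_0^t\cD\leq E_0\quad\text{for a.e. }t,
\qquad \cD:=\int\frac{|S|^2}{2\mu(\rho)},
\end{equation}
and, in distributions with the initial terms $\rho_0$ and $m_0$,
\begin{equation}\label{eq:relaxed}
\partial_t\rho+\Div m=0,\qquad \partial_tm+\Div\bM=\Div S,\qquad
\bM:=\bF(\rho,m)+R.
\end{equation}
\end{definition}

A finite-energy weak solution is a relaxed solution with $R=0$ and
$S=2\mu(\rho)\bD$. Since $\mu(\rho)\leq C(1+\rho)$, we have
$\|S\|_1^2\leq C\cD$. Hence $(\rho,m)$ is weakly continuous with values in
$L^\gamma\times L^{2\gamma/(\gamma+1)}$. By lower semicontinuity,
$E(t)+\int_0^t\cD\leq E_0$ for every $t$. We define, with
$\inf\emptyset=\infty$,
\begin{equation}\label{eq:Tstar}
T_*=\inf\Bigl\{t\geq0:\ E(t)+\int_0^t\cD<E_0
\text{ for some relaxed solution}\Bigr\}.
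\end{equation}

\begin{definition}
Suppose $T_*<\infty$. A relaxed solution is \emph{strict} if it is smooth on
$(T_*,\infty)\times\TT$, satisfies $\rho>0$ and $R\succ0$ there, and has
$\sup_{s\geq t}\cE(s)<E_0$ for each $t>T_*$.
\end{definition}

The next two lemmas are proved in Appendix~\ref{app:relax}.

\begin{lemma}\label{lem:rigid}
Relaxed solutions exist. On $[0,T_*)$ they all coincide and satisfy $S=0$,
$R=0$ and $E=E_0$. Moreover, $u=m/\rho$ satisfies $(u,0)\in\cW_\rho(0,\tau)$
for every $0<\tau<T_*$.
\end{lemma}

\begin{lemma}\label{lem:strict}
Suppose $T_*<\infty$ and let $T>0$. The density and momentum of any relaxed
solution can be approximated in $L^1(Q_T)$ by those of strict relaxed
solutions.
\end{lemma}

For a strict relaxed solution and $t>T_*$, set
\[
u=\frac m\rho,\qquad W=\sqrt\rho\,u,\qquad G=D(u)-\frac{S}{2\mu(\rho)}.
\]
We call $G$ the \emph{constitutive defect}. If two such solutions agree
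outside a compact subinterval of $(T_*,\infty)$, we put
\begin{align*}
d(\cU,\cU')={}&\sup_{t>T_*}\bigl(\|\rho'-\rho\|_2+\|m'-m\|_1+\|u'-u\|_1
+|\cE'-\cE|\bigr)\\
&+\Bigl\|\frac{S'}{\sqrt{\mu(\rho')}}-\frac S{\sqrt{\mu(\rho)}}
\Bigr\|_{L^2((T_*,\infty)\times\TT)}.
\end{align*}
Primes on these quantities refer to $\cU'$. If $\cU$ is strict and is
modified on a fixed compact time interval, the energy condition in the
definition of strictness persists once $\sup|\cE'-\cE|$ is small.

In the two propositions below, $\cU$ is strict, $I\Subset(T_*,\infty)$ is an
open interval, and $\eps>0$.

\begin{proposition}\label{prop:layers}
There is a strict $\cU'$, equal to $\cU$ for $t\notin I$, such that
\begin{gather}
d(\cU,\cU')+\sup_t\bigl(\|W'-W\|_2+\|R'-R\|_1\bigr)\leq\eps,
\label{eq:close}\\
\|G'\|_{L^1(I\times\TT)}+\|\sqrt{\mu(\rho')}\,G'\|_{L^2(I\times\TT)}
\leq\eps,\nonumber\\
\|\nabla(u'-u)\|_{L^1(I\times\TT)}\leq300\,\|G\|_{L^1(I\times\TT)}+\eps.
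\nonumber
\end{gather}
\end{proposition}

\begin{proposition}\label{prop:parcels}
Let $\chi\in C_c^\infty(I)$ with $0\leq\chi<1$. There is a strict $\cU'$,
equal to $\cU$ for $t\notin I$, such that $d(\cU,\cU')\leq\eps$ and, for every
$t\in I$,
\begin{gather*}
\|R'-(1-\chi^2)R\|_1+\|\nabla(u'-u)\|_1+\|G'-G\|_1\leq\eps,\\
\|W'-W\|_2^2\leq\int\tr R+\eps.
\end{gather*}
\end{proposition}

Both proofs use a nonnegative inverse of the divergence. Let
$f\in C_c^\infty(I\times\TT;\R^3)$ have zero spatial mean, and define
\[
\cN(f)=\inf\Bigl\{\sup_t\int\tr N:\ N\in C_c^\infty(I\times\TT),\
N=N^{\mathsf T}\succeq0,\ \Div N=f\Bigr\}.
\]
This functional is subadditive. We also write
\[
[f]_\ell=\sup_{t,x}\ \ell^{-3}\int_{B_\ell(x)}|f(t)|,\qquad
\|f\|_*=\sup_t\sup_{\|\phi\|_{C^1}\leq1}\int f(t)\cdot\phi.
\]

\begin{lemma}\label{lem:positive}
For $0<\ell\leq1/4$,
\begin{equation}\label{eq:N1}
\cN(f)\leq C\ell[f]_\ell+C_\ell\|f\|_*.
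\end{equation}
If $f=\Div B$ with $B\in C_c^\infty(I\times\TT)$ symmetric, then
\begin{equation}\label{eq:N2}
\cN(f)\leq C\ell[f]_\ell+C[B]_\ell.
\end{equation}
The constant $C$ is absolute. In particular, $\cN(f)\leq C\sup_t\|f\|_1$ and
$\cN(\Div B)\leq C\sup|B|$.
\end{lemma}

\begin{proof}
Take a smooth $0\leq\zeta\leq1$ with $\zeta=1$ on $[0,\ell/2]$, $\zeta=0$ on
$[\ell,\infty)$, and $|\zeta'|\leq C/\ell$. Let $g=(|f|^2+\epsilon^2)^{1/2}$
with $\epsilon>0$, and write $\nu=z/|z|$. The tensor
\[
N_0(t,x)=\frac3{4\pi}\int_{\R^3}\frac{\zeta(|z|)}{|z|^2}
\bigl(g+\nu\cdot f\bigr)(t,x-z)\,\nu\otimes\nu\,dz
\]
is smooth and nonnegative, and $\int\tr N_0\leq C\ell[g]_\ell$. For a smooth
function $w$ on the unit sphere, integration by parts along rays gives
\[
\Div\Bigl(\frac{\zeta}{|z|^2}\,w(\nu)\,\nu\otimes\nu\Bigr)
=\Bigl(\int_{\mathbb S^2}w\nu\Bigr)\delta_0+\frac{\zeta'}{|z|^2}\,w(\nu)\,\nu.
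\]
With $k(s)=-3\zeta'(s)/(4\pi s^2)$, it follows that
\[
\Div N_0=f-(k\nu)*g-(k\,\nu\otimes\nu)*f.
\]
Put $\psi(z)=\int_{|z|}^\infty k(s)\,ds$ and
$\varphi(z)=\int_{|z|}^\infty k(s)s^{-1}ds$. These functions are smooth and
supported in $\bar B_\ell$, with $|\psi|\leq C\ell^{-2}$ and
$|\varphi|\leq C\ell^{-3}$. They satisfy $k\nu=-\nabla\psi$ and
$k\nu_i\nu_j=\varphi\delta_{ij}-\partial_i(z_j\varphi)$. Therefore
\[
\Div N_0=f-\varphi*f+\nabla q,\qquad
q=\psi*g+\sum_j(z_j\varphi)*f_j,\qquad |q|\leq C\ell[g]_\ell.
\]

For \eqref{eq:N1}, take $B_0=\mathcal R(\varphi*f)$, so that
$|B_0|\leq C_\ell\|f\|_*$. For \eqref{eq:N2}, take $B_0=\varphi*B$, so that
$|B_0|\leq C[B]_\ell$. In both cases
\[
N=N_0+B_0-q\,\Id+\sup(|B_0|+|q|)\,\Id
\]
is nonnegative and has divergence $f$. Multiply $N$ by a time cutoff equal to
one on the support of $f$, and let $\epsilon\downarrow0$. The last two bounds
follow by taking $\ell=1/4$ in \eqref{eq:N1} and letting $\ell\downarrow0$ in
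\eqref{eq:N2}.
\end{proof}

\section{Slip Layers and the Constitutive Law}\label{sec:layers}

We prove Proposition~\ref{prop:layers}. Lemma~\ref{lem:cell} describes the
layer in a periodic cell, Lemma~\ref{lem:slip} inserts such layers into the
flow, and a covering argument concludes.

\subsection{The Corrugated Layer}

Let $1/\kappa\geq4$ be an integer. For $z\in\TT$ put
\[
\eta=\kappa^3,\qquad b=\kappa^6,\qquad
g(z_2)=\frac\eta{2\pi}\sin\frac{2\pi z_2}\eta,\qquad \Theta(z)=z_1-g(z_2).
\]
We represent $z_1$ and $\Theta$ in $[-1/2,1/2)$. The layer is
$\mathcal Z=\{|\Theta|\leq2b\}$. Its corrugation has small amplitude but
slope of order one.

\begin{lemma}\label{lem:cell}
There is a smooth symmetric tensor $A\succeq0$ on $\TT$ such that
$A\succeq\Id$ on $\mathcal Z$ and $\|A\|_1+\|\Div A\|_1\leq C\kappa$.
\end{lemma}

\begin{proof}
Fix $0\leq\zeta\in C_c^\infty(-3,3)$ with $\zeta=1$ on $[-2,2]$. The vector
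$\mathsf t=(g',1,0)$ satisfies $\mathsf t\cdot\nabla\Theta=0$. Set
\begin{align*}
A={}&\frac3{\kappa^2}\Bigl[\zeta\Bigl(\frac\Theta b\Bigr)
(\mathsf t\otimes\mathsf t+e_3\otimes e_3)
+\zeta\Bigl(\frac{z_1}\eta\Bigr)e_2\otimes e_2\Bigr]
+\zeta\Bigl(\frac\Theta b\Bigr)\zeta\Bigl(\frac{g'}\kappa\Bigr)e_1\otimes e_1.
\end{align*}
On $\mathcal Z$ we have $|z_1|\leq2\eta$, so both cutoffs in the bracket equal
one. Where $|g'|\leq\kappa$, the last term equals $e_1\otimes e_1$. Where
$|g'|>\kappa$, every $p\in\R^3$ satisfies
$p_1^2\leq2\kappa^{-2}((\mathsf t\cdot p)^2+p_2^2)$. In both cases
$A\succeq\Id$.

Next, $\|A\|_1\leq C\kappa^{-2}(b+\eta)\leq C\kappa$, and
\[
\Div A=\Bigl[\frac3{\kappa^2}\zeta\Bigl(\frac\Theta b\Bigr)g''
+\frac1b\zeta'\Bigl(\frac\Theta b\Bigr)\zeta\Bigl(\frac{g'}\kappa\Bigr)\Bigr]e_1.
\]
Here $|g''|\leq2\pi/\eta$, and the set $\{z_2:|g'|\leq3\kappa\}$ has measure at
most $C\kappa$. Thus $\|\Div A\|_1\leq C\kappa^{-2}b/\eta+C\kappa\leq C\kappa$.
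\end{proof}

\subsection{Insertion of the Layers}

Let $X(t,\cdot)$ be the flow of $u$ that equals the identity at a time
$t_0\in I$. For $x_0\in\TT$ and $O\in SO(3)$, the relation
$x=X(t,x_0+Oy)$ defines material coordinates $y=y(t,x)$ near $(t_0,x_0)$. Put
$F=\partial x/\partial y$. By the continuity equation, $n_0=\rho\det F$
depends only on $y$. Let $Q\Subset I\times\TT$ be an open space--time cube
centered at $(t_0,x_0)$. We take it so small that, near $\bar Q$, these
coordinates are defined and $F$, $F^{-1}$ have operator norm at most $2$.

\begin{lemma}\label{lem:slip}
Let $a\in C_c^\infty(Q)$ and $H=a\sym(Fe_3\otimes\nabla y_1)$. For every
$\eps>0$ there is a strict $\cU'$, equal to $\cU$ for $t\notin I$, such that
$(\rho',u',S')=(\rho,u,S)$ outside $Q$, estimate \eqref{eq:close} holds, and
\[
G'=G-H,\qquad \|\nabla(u'-u)\|_{L^1(Q)}\leq16\|a\|_{L^1(Q)}+\eps.
\]
\end{lemma}

\begin{proof}
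The tensor $H$ is trace-free because $Fe_3\cdot\nabla y_1=0$. We choose
$\kappa$ small, and then a period $h$ small. Constants $C$ depend on neither
parameter. Terms $O(h)$ and $O(1)$ are uniform in $(t,x)$, with constants that
may depend on $\kappa$. We regard functions on $Q$ as functions of $(t,x)$ or
of $(t,y)$, as convenient. Functions of $z$ are evaluated at $z=y/h$.

\step{Step 1: Density and velocity.}
Choose $\chi_1,\chi_2\in C_c^\infty(Q;[0,1])$ with $\chi_1=1$ near $\supp a$ and
$\chi_2=1$ on $\supp\chi_1$. Put
\[
\delta=b^{2/\alpha},\qquad \vartheta=\delta^{\chi_1}\in[\delta,1].
\]
Fix an integer $K\geq\max\{2,48/\alpha\}$ and a smooth even $\varphi\geq0$
with $\varphi=0$ on $[-1,1]$, $\varphi=1$ outside $[-2,2]$, and
$\int_\R(1-\varphi^K)=0$. Define
\[
\xi(z)=b\int_0^{\Theta/b}(1-\varphi^K),\qquad
\mathsf n=1-(1-\vartheta)\partial_{z_1}\xi
=\vartheta+(1-\vartheta)\varphi^K(\Theta/b).
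\]
Then $\xi$ is smooth and supported in $\mathcal Z$, $|\xi|\leq Cb$, and
$\vartheta\leq\mathsf n\leq C$. Near $\supp a$ we have $\vartheta=\delta$, so
$\mathsf n$ equals an even function $\mathsf n_*(z)$ there.

Fix an even $0\leq\beta_0\in C_c^\infty(-1,1)$ with integral one. Let $\Psi_0$
be the odd $1$-periodic function with $\Psi_0'(s)=b^{-1}\beta_0(s/b)-1$ for
$|s|\leq1/2$. The slip profile $\Psi(z)=\Psi_0(\Theta)-g(z_2)$ is odd, and
\begin{equation}\label{eq:sawtooth}
\nabla\Psi=-e_1+b^{-1}\beta_0(\Theta/b)\nabla\Theta.
\end{equation}
Since $\mathsf n_*\Psi$ is odd, the field
$V=\nabla\Delta^{-1}(\mathsf n_*\Psi)$ satisfies $\Div V=\mathsf n_*\Psi$. It
does not depend on $z_3$. In the variables $(t,y)$ set
\begin{align*}
n&=n_0-h\,\partial_{y_1}\bigl[n_0(1-\vartheta)\xi(y/h)\bigr],\\
j&=-h\,n_0\,\partial_t\vartheta\,\xi(y/h)\,e_1
+h^2\Div_y\bigl[n_0aV(y/h)\bigr]e_3-h^2\partial_{y_3}\bigl[n_0aV(y/h)\bigr].
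\end{align*}
Then $\partial_tn+\Div_yj=0$. Also $n=n_0\mathsf n+O(h)$, which is positive for
small $h$. Consequently
\[
\rho'=\rho\,\frac n{n_0},\qquad u'=u+w,\qquad w=F\,\frac jn
\]
solve the continuity equation. They equal $(\rho,u)$ outside $\supp\chi_1$, and
$\rho'\leq C$. Moreover $\rho'=\rho$ outside the set
$L=\supp\chi_1\cap\{y/h\in\mathcal Z\}$, whose time slices have measure at most
$Cb$.

\step{Step 2: Strain and stress.}
We have
\[
\frac jn=h\,\mathsf v+h^2\mathsf r,\qquad
\mathsf v=-\frac{\partial_t\vartheta\,\xi}{\mathsf n}\,e_1+a\Psi e_3,
\]
where $\mathsf r$ is a smooth function of $(t,y,z,h)$ up to $h=0$. Hence
\begin{equation}\label{eq:w}
w=O(h),\qquad (\partial_t+u\cdot\nabla)w=O(h),\qquad
\nabla w=F\,\nabla_z\mathsf v\,F^{-1}+O(h).
\end{equation}
The second bound holds because $y$ is constant along the flow of $u$. Now
$|\partial_t\vartheta|\leq C\vartheta|\log\delta|$, and
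$|\xi\nabla_z\mathsf n|\leq C(1-\vartheta)\varphi^{K-1}\leq C\mathsf n^{1-1/K}$.
It follows that
\[
|\nabla_z\mathsf v_1|\leq C|\log\delta|\,\delta^{-1/K}\ind_L
\leq C\kappa^{-1/2}\ind_L.
\]
The term $-e_1$ in \eqref{eq:sawtooth} contributes exactly $-H$ to $D(w)$.
Therefore
\[
|D(w)+H|\leq C\kappa^{-1/2}\ind_L+Cb^{-1}\ind_{L_0}+O(h),\qquad
L_0=\{a\neq0,\ |\Theta|\leq b\}.
\]
On $L_0$ we have $\mathsf n=\delta$. For small $h$ this gives
$\mu(\rho')\leq C\delta^\alpha=Cb^2$ there. Define
\[
S'=2\mu(\rho')\Bigl(\frac S{2\mu(\rho)}+D(w)+H\Bigr).
\]
Then $S'\in\mathbb S_0$ and $G'=G-H$. With
$P=(\rho'^\gamma-\rho^\gamma)\Id-(S'-S)$, the preceding bounds give
\begin{equation}\label{eq:stress-error}
\Bigl|\frac{S'}{\sqrt{\mu(\rho')}}-\frac S{\sqrt{\mu(\rho)}}\Bigr|+|P|
\leq C\kappa^{-1/2}\ind_L+O(h).
\end{equation}

\step{Step 3: Momentum balance.}
The change in the inertial terms is
\[
f=\partial_t(m'-m)+\Div(\rho'u'\otimes u'-\rho u\otimes u).
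\]
By the two continuity equations and \eqref{eq:w},
$f=(\rho'-\rho)(\partial_tu+u\cdot\nabla u)+O(h)$. Thus
$\|f\|_1\leq Cb+O(h)$.

The mean of $f$ is $\frac d{dt}\int(m'-m)$, and it need not vanish. We remove
it as follows. The function $\rho'-\rho$ is supported in $Q$, so the continuity
equations give $\int(m'-m)=\dot p$, where, in Euclidean coordinates on $Q$,
\[
p(t)=\int x\,(\rho'-\rho)\,dx=h\int n_0(1-\vartheta)\,\xi\,Fe_1\,dy.
\]
Every time derivative of $p$ is $O(h)$. Choose a smooth function $\varpi(x)$
with integral one, supported in the spatial section of $Q$ and away from the
spatial projection of $\supp\chi_2$. Add $p\cdot\nabla\varpi$ to $\rho'$ and
$-\dot p\,\varpi$ to $m'$. This preserves the continuity equation and makes
$\int m'=\int m$. Keep the formula for $S'$, with $w=u'-u$. The added terms and
their derivatives of order at most two are $O(h)$, and their support does not
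meet the region modified before. Hence $G'=G-H$, \eqref{eq:w},
\eqref{eq:stress-error} and the bound for $f$ remain true, and now $\int f=0$.

Let $A$ be given by Lemma~\ref{lem:cell}, and put
\[
B=C_1\kappa^{-1/2}\chi_2\,FA(y/h)F^{\mathsf T}.
\]
If $C_1$ is large, independently of $\kappa$ and $h$, then
\eqref{eq:stress-error} gives $B-P\succeq-c(t)\Id$ for some
$0\leq c\in C_c^\infty(I)$ with $c=O(h)$. By the chain rule,
\[
\Div_xB=h^{-1}C_1\kappa^{-1/2}\chi_2\,F\,(\Div A)(y/h)+O(1).
\]
A ball of radius $h$ meets a bounded number of periodic cells. Therefore
\[
[B]_h+h[\Div B]_h\leq C\kappa^{1/2}+O(h).
\]
Lemma~\ref{lem:positive} provides $N\succeq0$ with $\Div N=-f-\Div B$ and
$\int\tr N\leq C\kappa^{1/2}+O(h)$. Set
\[
R'=R+(B-P+c\,\Id)+N.
\]
Then \eqref{eq:relaxed} holds for $\cU'$, $R'\succeq R\succ0$, and
$\|R'-R\|_1\leq C\kappa^{1/2}+O(h)$.

\step{Step 4: Estimates.}
We have $|\rho'-\rho|+|m'-m|+|W'-W|\leq C\ind_L+O(h)$ and $u'-u=O(h)$. By
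\eqref{eq:stress-error}, the last term of $d(\cU,\cU')$ is at most
$C\kappa^{5/2}+O(h)$. These bounds, with the bound for $R'-R$, also control
$\sup|\cE'-\cE|$. This proves \eqref{eq:close}.

Finally, \eqref{eq:sawtooth}, \eqref{eq:w} and $|\nabla\Theta|\leq\sqrt2$ give
\[
|\nabla w|\leq4|a|\bigl(1+\sqrt2\,b^{-1}\beta_0(\Theta/b)\bigr)
+C\kappa^{-1/2}\ind_L+O(h).
\]
The periodic function $b^{-1}\beta_0(\Theta/b)$ has mean one. Hence
$\limsup_{h\to0}\|\nabla w\|_{L^1(Q)}\leq16\|a\|_{L^1(Q)}+C\kappa^{11/2}$.
\end{proof}

\subsection{Removal of the Constitutive Defect}

\begin{proof}[Proof of Proposition~\ref{prop:layers}]
Take a point of $I\times\TT$ at which $G=G_0\neq0$. Let
$\lambda_1\geq\lambda_2\geq\lambda_3$ be the eigenvalues of $G_0$, with
orthonormal eigenvectors $v_1,v_2,v_3$. Choose $O\in SO(3)$ with
\[
Oe_1=(v_1-v_3)/\sqrt2,\qquad Oe_3=(v_1+v_3)/\sqrt2,
\]
and put $a_0=\lambda_1-\lambda_3\leq\sqrt2|G_0|$. The matrix
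$G_0-a_0\sym(Oe_3\otimes Oe_1)$ has eigenvalues
$-\lambda_2/2,\lambda_2,-\lambda_2/2$. Since $\tr G_0=0$, we have
$|G_0|^2\geq6\lambda_2^2$, so this matrix has norm at most $|G_0|/2$. On every
sufficiently small cube $Q$ centered at the point, continuity gives
\[
|G-a_0\sym(Fe_3\otimes\nabla y_1)|\leq\tfrac23|G|,\qquad a_0\leq3|G|.
\]

By Vitali's theorem, there are finitely many such cubes, with disjoint
closures, and cutoffs $\chi_Q\in C_c^\infty(Q;[0,1])$ with
$\sum_Q\iint\chi_Q|G|\geq\frac12\|G\|_{L^1(I\times\TT)}$. Apply
Lemma~\ref{lem:slip} with $a=a_0\chi_Q$ in each cube in turn. The proof of that
lemma uses the material coordinates only on $Q$, and a modification in one
cube leaves $\rho,u,S$ unchanged in the others. For any $\eps'>0$ we obtain
\eqref{eq:close} with $\eps'$ in place of $\eps$ and, with norms on
$I\times\TT$,
\[
|G'|\leq|G|,\qquad \|G'\|_{L^1}\leq\tfrac56\|G\|_{L^1},\qquad
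\|\nabla(u'-u)\|_{L^1}\leq48\|G\|_{L^1}+\eps'.
\]
Repeat this $k$ times, with tolerances whose sum is less than
$\min\{\eps,1\}$. The increments of $\nabla u$ add up to at most
$288\|G\|_{L^1}+\eps$. The final defect satisfies
$\|G'\|_{L^1}\leq(5/6)^k\|G\|_{L^1}$ and
\[
\iint\mu(\rho')|G'|^2\leq\|\mu(\rho')\|_{L^2}\|G\|_{L^\infty}^{3/2}
\|G'\|_{L^1}^{1/2}.
\]
The norm $\|\mu(\rho')\|_{L^2}$ is bounded independently of $k$. It remains to
take $k$ large.
\end{proof}

\section{Fast Parcels and Nonlinear Convergence}\label{sec:parcels}

\begin{proof}[Proof of Proposition~\ref{prop:parcels}]
We choose five parameters in the following order: a large density $\Lambda$, a
small amplitude $\ell$, a small averaging length $\ell'$, a mesh size
$h\leq\ell'$ with $1/h\in\mathbb N$, and a small radius $r\leq h$. The mass
$\mathsf m$ of a parcel and its speed $\omega$ are defined by
\[
\mathsf m=\Lambda r^3=\frac{h^3}{4\omega^2}.
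\]
Constants $C$ do not depend on these parameters unless a subscript says so.
The symbol $o(1)$ refers to $r\to0$ with the other four fixed, uniformly in
time.

\step{Step 1: Trajectories.}
Put $v_k=\sqrt2\,\chi R^{1/2}e_k$, so that
$\sum_{k=1}^3v_k\otimes v_k=2\chi^2R$. For $1\leq k\leq3$, $0\leq l\leq3$, and a
phase $\vartheta\in\R/2\pi\mathbb Z$, define
\[
X_{kl}(t,\vartheta,y)=y+\ell s_l\,v_k(t,y),\qquad s_l=\sin(\vartheta+l\pi/2).
\]
For small $\ell$ these are diffeomorphisms in $y$. Note that $\sum_ls_l=0$ and
$\sum_ls_l^2=2$.

For $(k,l)\neq(k',l')$, consider the pairs $(y,y')$ such that
$X_{kl}(t,\vartheta,y)=X_{k'l'}(t,\vartheta,y')=x$ for some $(t,\vartheta,x)$.
They form a smooth image of a five-dimensional set, hence a null set in
$\TT\times\TT$. We can therefore choose one label in each cube of the $h$-grid,
for each $(k,l)$, so that no two of the corresponding points ever coincide. By
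compactness, their distances have a positive lower bound for $t\in\bar I$ and
all $\vartheta$. Now put $\vartheta=\omega t/\ell$, and denote the $12h^{-3}$
resulting curves by $X_i(t)$, with labels $y_i$. For small $r$ the balls
$B_r(X_i(t))$ are disjoint. Moreover,
\[
\omega^{-1}\dot X_i=v_k\cos(\vartheta+l\pi/2)+o(1),\qquad
\omega^{-2}\ddot X_i=-\ell^{-1}s_lv_k+o(1).
\]
Comparing a Riemann sum with its integral, we find
\begin{equation}\label{eq:parcel-energy}
\Bigl|\sum_i\mathsf m|\dot X_i|^2-\chi^2\int\tr R\Bigr|\leq Ch+o(1).
\end{equation}

\step{Step 2: Density and momentum.}
Let $\beta_r\geq0$ be a standard mollifier supported in $B_r$. Let
$\theta\in C_c^\infty(I;[0,1])$ equal one near $\supp\chi$. The parcels are at
rest whenever $\theta\neq1$. Define
\begin{gather*}
\varsigma_i=\theta\,\mathsf m\,\beta_r(x-X_i),\qquad
j=-\dot\theta\,\mathsf m\sum_i\nabla\Delta^{-1}\bigl(\beta_r(\cdot-y_i)-1\bigr),\\
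\tilde\rho=\rho-3\theta\omega^{-2},\qquad
\tilde m=m+j-\sum_i\mathsf m\dot X_i,\qquad \tilde u=\tilde m/\tilde\rho,\\
\rho'=\tilde\rho+\sum_i\varsigma_i,\qquad
m'=\tilde m+\sum_i\varsigma_i\dot X_i,\qquad S'=S.
\end{gather*}
Then $\partial_t\rho'+\Div m'=0$. The function $\mathsf m\beta_r$ is bounded by
$C\Lambda$ and tends to zero in every $L^p$ with $p<\infty$. Thus $j$,
$\partial_tj$, $\tilde\rho-\rho$ and $\tilde m-m$ are $o(1)$ in $W^{1,4}$, and
hence also in $L^\infty$. In particular, $\rho'$ lies between positive
constants that do not depend on $r$.

Since the parcels are disjoint,
\begin{gather}
u'=\tilde u+\sum_i\frac{\varsigma_i}{\tilde\rho+\varsigma_i}(\dot X_i-\tilde u),
\label{eq:parcel-velocity}\\
\frac{m'\otimes m'}{\rho'}+Y=\frac{\tilde m\otimes\tilde m}{\tilde\rho}
+\sum_i\varsigma_i\dot X_i\otimes\dot X_i,\qquad
Y=\sum_i\frac{\tilde\rho\,\varsigma_i}{\tilde\rho+\varsigma_i}
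(\dot X_i-\tilde u)^{\otimes2}.
\label{eq:two-species}
\end{gather}
Here $Y\succeq0$ and $\int\tr Y\leq Ch^{-3}r^3\omega^2\leq C/\Lambda$.

\step{Step 3: Momentum balance.}
Put $f_0=\sum_i\varsigma_i\ddot X_i$. By \eqref{eq:relaxed} and
\eqref{eq:two-species},
\[
\partial_tm'+\Div\bigl(\bF(\rho',m')+Y+R-S\bigr)=f_0-\int f_0+f_1,
\]
where
\[
f_1=\partial_tj+\Div\Bigl(\frac{\tilde m\otimes\tilde m}{\tilde\rho}
-\frac{m\otimes m}\rho\Bigr)+\nabla(\rho'^\gamma-\rho^\gamma).
\]
The balls contribute at most $C_\Lambda h^{-3}r^2$ to the $L^1$ norm of the last
term. Hence $\|f_1\|_1=o(1)$, and $\cN(-f_1)=o(1)$.

Let $\|\phi\|_{C^1}\leq1$. Up to an error bounded by $C_\ell h+o(1)$, the
integral $\int f_0\cdot\phi$ equals
\begin{align*}
&-\frac1{4\ell}\sum_{k,l}\int s_l\,v_k\cdot\phi(y+\ell s_lv_k)\,dy\\
&\qquad=-\frac14\sum_{k,l}s_l^2\int_0^1\!\!\int
v_k\otimes v_k:(\nabla\phi)(y+\tau\ell s_lv_k)\,dy\,d\tau
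=:-\int R_\ell:\nabla\phi.
\end{align*}
The first equality uses $\sum_ls_l=0$. A change of variables defines the smooth
symmetric tensor $R_\ell$. It satisfies $|R_\ell-\chi^2R|\leq C\ell$ and
$|\nabla R_\ell|\leq C$, uniformly in the phase. Thus
$f_2=f_0-\int f_0-\Div R_\ell$ satisfies $\|f_2\|_*\leq C_\ell h+o(1)$. A ball
of radius $\ell'$ meets at most $C(\ell'/h)^3$ parcels, and each has
$\mathsf m|\ddot X_i|\leq Ch^3/\ell$. So $[f_2]_{\ell'}\leq C/\ell$.

By Lemma~\ref{lem:positive}, there is $N\succeq0$ with
\[
\Div N=\Div(\chi^2R-R_\ell)-f_1-f_2,\qquad
\int\tr N\leq C\ell+C\frac{\ell'}\ell+C_{\ell,\ell'}h+o(1).
\]
Set $R'=(1-\chi^2)R+Y+N\succ0$. Then \eqref{eq:relaxed} holds for $\cU'$. With
the parameters chosen in the stated order, $\|R'-(1-\chi^2)R\|_1$ is as small as
we wish.

\step{Step 4: Estimates.}
Clearly $\|\rho'-\rho\|_2+\|m'-m\|_1=o(1)$. Since $\omega r^2\to0$,
\eqref{eq:parcel-velocity} gives
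\[
\|u'-u\|_{W^{1,1}}\leq C_\Lambda h^{-3}\omega r^2+o(1)=o(1).
\]
The stress is unchanged and $\rho'$ is bounded below. Hence $\|G'-G\|_1$ and
the last term of $d(\cU,\cU')$ are $o(1)$. Taking the trace in
\eqref{eq:two-species} and using \eqref{eq:parcel-energy}, we get
\[
|\cE'-\cE|\leq\tfrac12\sup_t\int\tr N+Ch+o(1).
\]
Outside the balls, $W'\to W$ uniformly. On their union, the integral of $|W|^2$
is $o(1)$. By \eqref{eq:two-species}, the integral of $|W'|^2$ there is at most
$\sum_i\mathsf m|\dot X_i|^2+o(1)$. The bound for $W'-W$ now follows from
\eqref{eq:parcel-energy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) is contained in Lemma~\ref{lem:rigid}. If $T_*=\infty$, that lemma
gives the whole theorem, with $\bD=0$. Assume $T_*<\infty$. Let $\cU_1$ be any
strict relaxed solution; one exists by Lemma~\ref{lem:strict}. We construct a
solution as in (ii) whose density and momentum are arbitrarily close to those
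of $\cU_1$ in $L^\infty_tL^1_x$.

\step{Step 1: The iteration.}
Let $I_n=(T_*+1/n,T_*+n)$, so that $I_1$ is empty. We construct strict $\cU_n$
with
\begin{equation}\label{eq:induction}
\begin{gathered}
E_0-\cE_n+\int\tr R_n\leq2^{-n}\quad\text{on }I_n,\\
\|G_n\|_{L^1(I_n\times\TT)}+\|\sqrt{\mu(\rho_n)}\,G_n\|_{L^2(I_n\times\TT)}
\leq2^{-n}.
\end{gathered}
\end{equation}
Given $\cU_n$, choose $\chi\in C_c^\infty(I_{n+2})$ with $0\leq\chi<1$ and with
$\chi$ very close to one on $I_{n+1}$. Then perform three operations.
\begin{enumerate}
\item Add $\frac23\chi(E_0-\cE_n)\Id$ to $R_n$. This tensor is constant in
space, so \eqref{eq:relaxed} is unaffected. The unused energy becomes
$(1-\chi)(E_0-\cE_n)$. The new stress has $\int\tr R\leq2E_0$ everywhere, and
$\int\tr R\leq2^{1-n}$ on $I_n$.
\item Apply Proposition~\ref{prop:parcels} on $I_{n+2}$ with this $\chi$.
\item Apply Proposition~\ref{prop:layers} separately on $I_n$ and on each
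component of $I_{n+1}\setminus\bar I_n$.
\end{enumerate}
With small tolerances, this gives \eqref{eq:induction} for $n+1$ and
\begin{equation}\label{eq:increments}
\sup_{I_n}\|W_{n+1}-W_n\|_2^2+\|u_{n+1}-u_n\|_{L^1(I_n;W^{1,1})}\leq C2^{-n}.
\end{equation}

Once $\cU_n$ is constructed, we require all later tolerances to add up to less
than a number $\eps_n\leq2^{-n}$. Since $\cU_n$ is smooth and $\rho_n>0$ on
$\bar I_n\times\TT$, we can choose $\eps_n$ with the following property. Every
$\rho\geq0$ with $\sup_{I_n}\|\rho-\rho_n\|_2\leq\eps_n$ satisfies, on
$I_n\times\TT$,
\begin{equation}\label{eq:weights}
|\{\rho=0\}|+\|(\sqrt\rho-\sqrt{\rho_n})u_n\|_{L^2}
+\bigl\|\bigl(\sqrt{\mu(\rho)}-\sqrt{\mu(\rho_n)}\bigr)D(u_n)\bigr\|_{L^2}
\leq2^{-n}.
\end{equation}
The number $\eps_1$ can be taken arbitrarily small.

\step{Step 2: Passage to the limit.}
All $\cU_n$ agree for $t<T_*$. By the definition of $d$, there are $\rho$ and
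$m$ such that $\|\rho_n-\rho\|_2+\|m_n-m\|_1\leq\eps_n$ for all $t>T_*$. The
sequence $S_n/\sqrt{\mu(\rho_n)}$ converges in $L^2((T_*,\infty)\times\TT)$. By
\eqref{eq:increments}, for each $k$,
\[
W_n\to W\ \text{ in }C(\bar I_k;L^2),\qquad
u_n\to u\ \text{ in }L^1(I_k;W^{1,1}).
\]
Convergence in measure gives $W=\sqrt\rho\,u$ and $m=\rho u$. Together with
\eqref{eq:induction}, it also identifies the strong $L^2$ limit
\begin{equation}\label{eq:stress-limit}
\frac{S_n}{2\sqrt{\mu(\rho_n)}}=\sqrt{\mu(\rho_n)}\,\bigl(D(u_n)-G_n\bigr)
\longrightarrow\sqrt{\mu(\rho)}\,D(u).
\end{equation}
Put $\bD=D(u)$ for $t>T_*$ and $\bD=0$ for $t<T_*$. Then
$S_n\to2\mu(\rho)\bD$ in $L^1(Q_T)$. For each $t>T_*$ we have
$\bM_n(t)\to\bF(\rho,m)(t)$ in $L^1$, and $\|\bM_n(t)\|_1\leq CE_0$. By dominated
convergence, both equations of Definition~\ref{def:weak} hold on
$[0,\infty)\times\TT$, with their initial terms. The first line of
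\eqref{eq:induction} gives \eqref{eq:equality} for $t>T_*$, and
Lemma~\ref{lem:rigid} gives it for $t<T_*$.

By \eqref{eq:weights}, $\rho>0$ almost everywhere for $t>T_*$. By
\eqref{eq:induction}, \eqref{eq:weights} and \eqref{eq:stress-limit}, the smooth
pairs $(u_n,D(u_n))$ converge to $(u,\bD)$ in the space \eqref{eq:hilbert} on
each $I_k$. So $(u,\bD)\in\cW_\rho(I_k)$. Combining this with
Lemma~\ref{lem:rigid} by time cutoffs that vanish near $T_*$, we obtain
$(u,\bD)\in\cW_\rho(0,T)$ for every $T$.

Let $\mathsf b\in C^1([0,\infty))$ have compactly supported derivative. On
$(T_*,\infty)$ the smooth pairs $(\rho_n,u_n)$ satisfy
\[
\partial_t\mathsf b(\rho)+\Div(\mathsf b(\rho)u)
+\bigl(\rho\mathsf b'(\rho)-\mathsf b(\rho)\bigr)\Div u=0.
\]
This identity passes to the limit, because $u_n$ converges in
$L^1_{\mathrm{loc}}W^{1,1}$ and the coefficients are bounded and converge in
measure. This proves (ii).

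\step{Step 3: Nonuniqueness and density.}
Let $T>T_*$. Take a nonzero $\Phi\in C_c^\infty((T_*,T)\times\TT;\R^3)$ with zero
divergence and zero spatial mean. Replace $(m_1,\bM_1)$ by
$(m_1+s\Phi,\bM_1-s\mathcal R\partial_t\Phi)$, keeping $\rho_1$ and $S_1$. For
small $|s|$ the result is again strict. Each of these distinct momenta is a
limit of momenta of solutions as in (ii). Hence those solutions have infinitely
many distinct restrictions to $(T_*,T)$, which is (iii).

An Euler solution as in (iv) is a relaxed solution with $S=R=0$. So (iv)
follows from Lemma~\ref{lem:strict} and the construction above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
By \cite{Kato}, the isentropic Euler system has a $C^1$ solution $(\rho,u)$ with
these data and with $\rho>0$ on some interval $[0,t_1]$. Restarting at $t_1$, as
in Appendix~\ref{app:relax}, extends it to a relaxed solution. Suppose $T_*>0$.
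Lemma~\ref{lem:rigid} and the lower bound for $\rho$ give $D(u)=0$ for small
$t$. On the torus,
$\|D(u)\|_2^2=\frac12\|\nabla u\|_2^2+\frac16\|\Div u\|_2^2$. Hence $u$ does not
depend on $x$, and it is constant by conservation of mass and momentum. The
momentum equation then gives $\nabla\rho^\gamma=0$. So the data are constant, a
contradiction.
\end{proof}

\appendix
\section{The Convex Relaxation}\label{app:relax}

\subsection{Averaging and Restarting}

We always average tuples in the variables $(\rho,m,S,\bM)$, in which
\eqref{eq:relaxed} is linear. For each $p\in\R^3$, the function
$p\cdot\bF(\rho,m)p$ is convex and lower semicontinuous. Since $\mu$ is concave,
so is $|S|^2/\mu(\rho)=\sup_\Xi\,(2S:\Xi-\mu(\rho)|\Xi|^2)$. Moreover,
\begin{equation}\label{eq:convex-energy}
E+\frac12\int\tr R=\frac12\int\tr\bM
+\Bigl(\frac1{\gamma-1}-\frac32\Bigr)\int\rho^\gamma,
\end{equation}
and the last coefficient is nonnegative. Thus averages and weak-star limits
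preserve the constraint $\bM\succeq\bF(\rho,m)$. The energy $\cE$ of an average
is at most the average of the energies, and upper bounds for
\eqref{eq:convex-energy} pass to weak-star limits.

We use the following result of Breit, Feireisl and Hofmanov\'a \cite{BFH}, in
the formulation of \cite[Section~4]{BFH2}. Let $\gamma>1$, and let data on $\TT$
have finite energy $\bar E$. Then there are a global weakly continuous pair
$(\rho,m)$ with these data, and weak-star measurable families of measures
$\mathfrak R_v(t)\succeq0$ and $\mathfrak R_p(t)\geq0$, such that
\eqref{eq:relaxed} holds with $S=0$ and $R=\mathfrak R_v+\mathfrak R_p\Id$, and
\[
E(t)+\frac12\int\tr\mathfrak R_v(t)+\frac1{\gamma-1}\int\mathfrak R_p(t)
\leq\bar E\quad\text{for a.e. }t.
\]
Since $3/2\leq1/(\gamma-1)$, this is a relaxed solution for those data. We call
a relaxed solution with $S=0$ \emph{inviscid}.

To \emph{restart} a relaxed solution at a time $t_1$, replace it for $t>t_1$ by
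an inviscid one with data $(\rho,m)(t_1)$. The result is a relaxed solution with
the original data, and
\begin{equation}\label{eq:restart}
\cE(t)\leq E(t_1)+\int_0^{t_1}\cD\qquad\text{for a.e. }t>t_1.
\end{equation}

\subsection{The Phase Without Dissipation}

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
\step{Step 1: Uniqueness.}
Fix an inviscid relaxed solution $\cU$, and let $\cU'$ be any relaxed solution.
For $t<T_*$, the identity $E(t)+\int_0^t\cD=E_0$ holds for $\cU$, for $\cU'$, and
for their midpoint. Every term in it is convex. Strict convexity of
$\rho^\gamma$ gives $\rho'(t)=\rho(t)$. Strict convexity of $|m|^2/\rho$ in $m$
then gives $m'(t)=m(t)$. So $E'(t)=E(t)=E_0$, and \eqref{eq:budget} forces $S'=0$
and $R'=0$ on $(0,T_*)$.

\step{Step 2: A dual pair.}
Fix $0<\tau<T_*$. Let $(u+f,\Xi)$ be the orthogonal projection of $(u,0)$ onto
$\cW_\rho(0,\tau)$ in the Hilbert space \eqref{eq:hilbert}. We must show that
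$(f,\Xi)=0$. This pair is orthogonal to $\cW_\rho(0,\tau)$, which means
\[
\Div(\mu(\rho)\Xi)=\rho f.
\]
It is also orthogonal to $\psi(t)(u+f,\Xi)$ for every smooth $\psi$. Hence, for
almost every $t<\tau$,
\begin{equation}\label{eq:gain}
\frac12\int\rho\bigl(|u+f|^2-|u|^2\bigr)=-g(t),\qquad
g(t):=\int\Bigl(\frac12\rho|f|^2+\mu(\rho)|\Xi|^2\Bigr).
\end{equation}
Extend $f$, $\Xi$ and $g$ by zero for $t>\tau$.

\step{Step 3: A relaxed solution with unused energy.}
We realize the force $\eps\rho f$ by giving the velocity $u+f$ to a fraction
$\eps\,dt$ of the gas during each time $dt$. Fix $0<\eps\leq1/2$ with
$\eps\tau\leq1/2$. Let $h=\tau/K$ and $t_k=kh$ for $0\leq k\leq K$. For
$k\geq1$, let $\cU^k$ be an inviscid relaxed solution on $[t_k,\infty)$ with
data
\[
\frac1h\int_{t_{k-1}}^{t_k}(\rho,m+\rho f)\,ds.
\]
By Jensen's inequality and \eqref{eq:gain}, these data have energy at most
$E_0-h^{-1}\int_{t_{k-1}}^{t_k}g$. Let $K(t)$ be the number of indices $k\geq1$
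with $t_k\leq t$, and form the average
\[
\cU_h(t)=\bigl(1-\eps hK(t)\bigr)\cU(t)+\eps h\sum_{k=1}^{K(t)}\cU^k(t).
\]
Its density is at least $\rho/2$, and its energy \eqref{eq:convex-energy} is at
most $E_0-\eps\int_0^{hK(t)}g$. It solves \eqref{eq:relaxed} with $S=0$ and with
the additional source
\[
\eps\sum_{k=1}^K\delta_{t=t_k}\Bigl(\int_{t_{k-1}}^{t_k}(\rho,m+\rho f)\,ds
-h\,(\rho,m)(t_k)\Bigr).
\]
By weak continuity of $(\rho,m)$, this source tends to $(0,\eps\rho f)$ in
distributions as $h\to0$.

Take a weak-star limit $(\hat\rho,\hat m,\hat\bM)$, and put
$\hat S=\eps\mu(\rho)\Xi$. Then \eqref{eq:relaxed} holds with the original data.
The function $\mu$ is concave and nondecreasing, and $\hat\rho\geq\rho/2$, so
$\mu(\hat\rho)\geq\mu(\rho)/2$. Thus $\hat\cD\leq\eps^2g$, and
\[
\hat\cE(t)\leq E_0-(\eps-\eps^2)\int_0^tg\qquad\text{for a.e. }t.
\]
This is therefore a relaxed solution. If $\int_0^\tau g>0$, it has unused energy
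at times in $(\tau,T_*)$, which contradicts \eqref{eq:Tstar}. Hence $g=0$.
\end{proof}

\subsection{Regularization}

We use one elementary fact. Suppose a function on $(T_*,\infty)$ has a positive
lower bound on each compact subinterval. Then there is a smooth function on
$[0,\infty)$ that vanishes on $[0,T_*]$, is positive afterwards, and has its
derivatives of order $0,1,2$ bounded by the given function. It is obtained as a
locally finite sum of bumps with small coefficients.

\begin{proof}[Proof of Lemma~\ref{lem:strict}]
\step{Step 1: Unused energy at every time after $T_*$.}
By \eqref{eq:Tstar}, there are times $t_k\geq T_*$ with $t_k\to T_*$, and relaxed
solutions with $E(t_k)+\int_0^{t_k}\cD=E_0-\epsilon_k$ and $\epsilon_k>0$. Restart
the $k$th solution at $t_k$ and call the result $\cU^k$. Replace the given
relaxed solution $\cU$ by
\[
(1-\theta)\,\cU+\theta\sum_{k\geq1}2^{-k}\cU^k.
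\]
For small $\theta>0$ this changes $(\rho,m)$ little in $L^1(Q_T)$. By
\eqref{eq:restart}, we now have
\[
\cE(t)\leq E_0-\sigma(t),\qquad
\sigma(t)=\theta\sum_{t_k<t}2^{-k}\epsilon_k.
\]
The function $\sigma$ is bounded and nondecreasing, and it is positive for
$t>T_*$.

\step{Step 2: Smoothing in space.}
Choose a smooth $\delta(t)$ that vanishes on $[0,T_*]$ and satisfies
$0<\ddot\delta\leq c\sqrt\sigma\,e^{-t}$ afterwards. Then
$\dot\delta\leq c\sqrt\sigma$ and $\delta\leq ct\sqrt\sigma$, so
$\dot\delta^2+\delta\ddot\delta\leq2c^2\sigma$. For $\xi\in\R^3$, pass to an
accelerated frame:
\[
(\rho^\xi,m^\xi,S^\xi,R^\xi)(t,x)
=(\rho,\ m+\dot\delta\rho\,\xi,\ S,\ R)(t,x-\delta\xi).
\]
This tuple satisfies the continuity equation, and the momentum equation with the
force $\ddot\delta\rho^\xi\xi$. Its initial data are unchanged. Average over a
standard Gaussian $\xi$, and denote the resulting density, momentum and stress
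by $\rho_1,m_1,S_1$. Gaussian integration by parts gives
$\Ex[\rho^\xi\xi]=-\delta\nabla\rho_1$. Hence \eqref{eq:relaxed} holds with
\[
\bM_1=\Ex\,\bM^\xi+\delta\ddot\delta\,\rho_1\Id\succeq\bF(\rho_1,m_1).
\]
For small $c$,
\[
\cE_1\leq\cE+\tfrac32\mathfrak m\,(\dot\delta^2+\delta\ddot\delta)
\leq E_0-\sigma/2.
\]
For $t>T_*$ the new fields are convolutions with smooth kernels, and $\rho_1>0$.
All spatial derivatives of $\rho_1,m_1,\bM_1$ are locally bounded there. Those of
$S_1$ lie in $L^2_{\mathrm{loc}}((T_*,\infty);L^\infty)$.

\step{Step 3: Smoothing in time.}
Put $\sigma_1(t)=\sigma((t+T_*)/2)$. Choose smooth functions $\kappa$ and $h$ that
vanish on $[0,T_*]$ and are positive afterwards, with
\[
\kappa\leq\sigma_1/12,\qquad h\leq(t-T_*)/2,\qquad
|\dot h|\leq\min\{1/2,c\sigma_1\}.
\]
Let $\zeta$ be a random variable with a smooth even density supported in
$(-1,1)$, and put $\tau(t)=t+\zeta h(t)$. Define
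\begin{gather*}
\rho_2=\Ex[\rho_1(\tau)],\qquad m_2=\Ex[\dot\tau\,m_1(\tau)],\qquad
S_2=\Ex[\dot\tau^2S_1(\tau)],\\
\bM_2=\Ex[\dot\tau^2\bM_1(\tau)]-\ddot h\,\mathcal R\,\Ex[\zeta m_1(\tau)]
+\kappa\,\Id.
\end{gather*}
The argument of $\mathcal R$ has zero mean, because $\int m_1$ is constant and
$\Ex\zeta=0$. The chain rule gives \eqref{eq:relaxed} with the original data.
For $t>T_*$, the substitution $s=t+\zeta h(t)$ writes each expectation as an
integral against a smooth kernel. So all fields are smooth there, and
$\rho_2>0$.

Let $C(t)$ denote functions that are locally bounded on $(T_*,\infty)$ and do not
depend on $h$. We have
\[
\dot\tau^2\bF(\rho_1,m_1)=\bF(\rho_1,\dot\tau m_1)+(\dot\tau^2-1)\rho_1^\gamma\Id.
\]
Convexity therefore gives
\[
R_2=\bM_2-\bF(\rho_2,m_2)\succeq
\bigl(\kappa-C(t)(|\dot h|+|\ddot h|)\bigr)\Id.
\]
It also gives $\cD_2\leq\Ex[\dot\tau^4\cD_1(\tau)]$. Change variables in the time
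integral, and use \eqref{eq:convex-energy} and $\tau(t)\geq(t+T_*)/2$. This
yields
\[
\cE_2(t)\leq\bigl(1+c\sigma_1(t)\bigr)^3\Bigl(E_0-\frac{\sigma_1(t)}2\Bigr)
+\frac32\kappa(t)+C(t)|\ddot h(t)|.
\]
Take $c$ small, and then take $h$ with $C(t)(|\dot h|+|\ddot h|)\leq\kappa/2$. We
obtain $R_2\succ0$ and $\cE_2\leq E_0-\sigma_1/4$. So the new relaxed solution is
strict. Finally, $\delta,\dot\delta$ and then $h,\dot h$ can be taken uniformly
small on bounded intervals. Hence $(\rho_2,m_2)$ is as close to $(\rho,m)$ in
$L^1(Q_T)$ as we wish.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alberti} G.~Alberti, \emph{A Lusin type theorem for gradients},
J. Funct. Anal. \textbf{100} (1991), 110--118.

\bibitem{BM} D.~W. Boutros and S.~Markfelder, \emph{Non-uniqueness of
global-in-time admissible weak solutions to the isentropic compressible Euler
equations for a dense set of initial data}, arXiv:2606.14308.

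\bibitem{BFH} D.~Breit, E.~Feireisl and M.~Hofmanov\'a, \emph{Solution semiflow
to the isentropic Euler system}, Arch. Ration. Mech. Anal. \textbf{235} (2020),
167--194.

\bibitem{BFH2} D.~Breit, E.~Feireisl and M.~Hofmanov\'a, \emph{Generalized
solutions to models of inviscid fluids}, arXiv:1907.00757.

\bibitem{BD} D.~Bresch and B.~Desjardins, \emph{Existence of global weak
solutions for a 2D viscous shallow water equations and convergence to the
quasi-geostrophic model}, Comm. Math. Phys. \textbf{238} (2003), 211--223.

\bibitem{BVY} D.~Bresch, A.~Vasseur and C.~Yu, \emph{Global existence of
entropy-weak solutions to the compressible Navier--Stokes equations with
non-linear density dependent viscosities}, J. Eur. Math. Soc. \textbf{24}
(2022), 1791--1837.

\bibitem{BV} T.~Buckmaster and V.~Vicol, \emph{Nonuniqueness of weak solutions
to the Navier--Stokes equation}, Ann. of Math. \textbf{189} (2019), 101--144.

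\bibitem{CC} S.~Chapman and T.~G. Cowling, \emph{The Mathematical Theory of
Non-Uniform Gases}, 3rd ed., Cambridge University Press, 1970.

\bibitem{CVY} R.~M. Chen, A.~F. Vasseur and C.~Yu, \emph{Global ill-posedness
for a dense set of initial data to the isentropic system of gas dynamics},
Adv. Math. \textbf{393} (2021), 108057.

\bibitem{DS} C.~De Lellis and L.~Sz\'ekelyhidi Jr., \emph{On admissibility
criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal.
\textbf{195} (2010), 225--260.

\bibitem{DO} G.~Del Piero and D.~R. Owen, \emph{Structured deformations of
continua}, Arch. Ration. Mech. Anal. \textbf{124} (1993), 99--155.

\bibitem{FJL} E.~Feireisl, A.~J\"ungel and M.~Luk\'a\v{c}ov\'a-Medvid'ov\'a,
\emph{Maximal dissipation and well-posedness of the Euler system of gas
dynamics}, arXiv:2501.05134.

\bibitem{FNP} E.~Feireisl, A.~Novotn\'y and H.~Petzeltov\'a, \emph{On the
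existence of globally defined weak solutions to the Navier--Stokes equations},
J. Math. Fluid Mech. \textbf{3} (2001), 358--392.

\bibitem{Inc} \emph{Global existence of admissible weak solutions for the
incompressible Euler equations}, preprint, arXiv:2612.15427.

\bibitem{HPZ} G.~Hong, H.~Peng and C.~Zhu, \emph{Global renormalized
finite-energy weak solutions to the three-dimensional compressible
Navier--Stokes system on tori for $\gamma>4/3$}, arXiv:2611.25843.

\bibitem{Kato} T.~Kato, \emph{The Cauchy problem for quasi-linear symmetric
hyperbolic systems}, Arch. Ration. Mech. Anal. \textbf{58} (1975), 181--205.

\bibitem{LX} J.~Li and Z.~Xin, \emph{Global existence of weak solutions to the
barotropic compressible Navier--Stokes flows with degenerate viscosities},
arXiv:1504.06826.

\bibitem{LQZZ} Y.~Li, P.~Qu, Z.~Zeng and D.~Zhang, \emph{Non-uniqueness for the
hypo-viscous compressible Navier--Stokes equations}, arXiv:2212.05844.

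\bibitem{Lions} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics.
Vol.~2: Compressible Models}, Oxford University Press, 1998.

\bibitem{LXY} T.-P. Liu, Z.~Xin and T.~Yang, \emph{Vacuum states for
compressible flow}, Discrete Contin. Dyn. Syst. \textbf{4} (1998), 1--32.

\bibitem{LZ} Y.~Liu and P.~Zhang, \emph{Compactness from fractional momentum
bounds and weak solutions of the compressible Navier--Stokes equations},
arXiv:2611.27830.

\bibitem{MV} A.~Mellet and A.~Vasseur, \emph{On the barotropic compressible
Navier--Stokes equations}, Comm. Partial Differential Equations \textbf{32}
(2007), 431--452.

\bibitem{MS} S.~Modena and G.~Sattig, \emph{Convex integration solutions to the
transport equation with full dimensional concentration}, Ann. Inst.
H.~Poincar\'e C Anal. Non Lin\'eaire \textbf{37} (2020), 1075--1108.

\bibitem{Serre} D.~Serre, \emph{Divergence-free positive symmetric tensors and
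fluid dynamics}, Ann. Inst. H.~Poincar\'e C Anal. Non Lin\'eaire \textbf{35}
(2018), 1209--1234.

\bibitem{VY} A.~Vasseur and C.~Yu, \emph{Existence of global weak solutions for
3D degenerate compressible Navier--Stokes equations}, Invent. Math.
\textbf{206} (2016), 935--974.

\bibitem{Zhikov} V.~V. Zhikov, \emph{Weighted Sobolev spaces}, Sb. Math.
\textbf{189} (1998), 1139--1170.

\end{thebibliography}

\end{document}
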